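# Topological Order at Nonzero Temperature in Three-Dimensional Translation-Invariant Stabilizer Codes

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine which translation-invariant topological stabilizer Hamiltonians on qubits remain topologically ordered at nonzero temperature in three dimensions. If the model has no mobile fermion, its Gibbs state at every positive temperature is exactly a mixture of states prepared by circuits whose range is independent of the system size. The same holds for every translation-invariant CSS Hamiltonian, including the cubic code, all quantum fractal codes, the X-cube model and the toric code. If the model has a mobile fermion, even approximating its low-temperature Gibbs state requires a range linear in the side of the system. The two cases are separated by a normal form for the commutation relations of local operators.

## I. Introduction

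Hastings calls a thermal state topologically ordered if no short-range circuit can produce it from a classical ensemble [1]. He showed that the three-dimensional toric code is trivial in this sense at every positive temperature, and asked about Haah's cubic code [2].

Siva and Yoshida [3] answered by moving excitations into randomly missing terms of the Hamiltonian, which act as sinks. On a torus of side $L$, they approximated the Gibbs state of the cubic code with range $O(e^{3\beta}\log L)$. Their proof uses the special form of the polynomials defining the code. They left open the cases of arbitrary polynomials and of arbitrary translation-invariant stabilizer codes.

Later work shows that the general answer must depend on the model. The cubic code thermalizes rapidly at all temperatures [4]. The fermionic toric code, however, is topologically ordered at low temperature [5, 6]. Without translation invariance, even self-correction is possible in three dimensions [7]. A separate question is whether the range has to grow with $L$. Size-independent decompositions of Gibbs states are known at high temperature [8] and in one dimension [9].

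**Main results:** We prove that a translation-invariant topological stabilizer Hamiltonian on qubits in three dimensions has thermal topological order at low temperature if and only if it has a mobile fermion. No assumption is made about its fractons, its flux loops or the relations among its checks. This settles the question of Ref. [3] for these codes. It also shows that the mechanism of Ref. [5] is the only one available to them.

On the trivial side we remove both the approximation error and the dependence on $L$. For the cubic code, the range becomes $O((1+\beta)e^{\beta/2})$ with zero error. If the classical ensemble must come from one fixed local Hamiltonian, we obtain range $O(e^{\beta/2}\sqrt{\log(L/\epsilon)})$ with error $\epsilon$.

We use Haah's polynomial formalism [10] and the sinks of Refs. [1, 3]. Free resolutions have been used before to classify mobile excitations [11, 12]. Our splitting lemma adapts the pinning argument of Ref. [8]. The lower bound follows the strategy of Refs. [5, 13], which we extend to arbitrary codes. The main new steps are the normal form of Lemma 2, the model-independent sink estimate of Lemma 4, and the exact decomposition in Section IV.

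**Plan of the paper:** Section II gives the definitions and theorems. Section III derives the normal form and shows how to clean excitations. Section IV proves exact preparation at constant range. Section V treats codes with a fermion, and Section VI lists open problems.

## II. Thermal topological order

Place $q$ qubits on each site of $\mathbb Z_L^3$, and let
$$H=\sum_j \frac{1-S_j}{2},\qquad \rho_\beta=\frac{e^{-\beta H}}{\operatorname{Tr}e^{-\beta H}}.$$
The *checks* $S_j$ are the translates of $m_0$ fixed local Pauli operators. They commute and have a common $+1$ eigenvector. The constants $c,C$, and those implicit in $O(\cdot)$, depend only on these operators.

Write $\Pi_s$ for the projector onto the states with syndrome $s$. We call $s$ *realizable* if $\Pi_s\neq0$, or equivalently if $s$ is the syndrome of a Pauli operator. All nonzero $\Pi_s$ have the same rank.

As in Refs. [1, 3], the range of a circuit is its depth times the largest diameter of a gate.

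**Definition 1.** A state is *$R$-preparable* if it is a convex combination of states obtained by applying a range-$R$ unitary circuit to a product state and discarding on-site ancillas.

When ancilla dimensions and classical couplings are unrestricted, Hastings' $(R,\epsilon)$-triviality amounts to being within $\epsilon$ of such a state [1]. Every state is $O(L)$-preparable, so we may always assume that $L$ exceeds a large multiple of the range under discussion.

### A. Polynomials and charges

Let $\mathcal A=\mathbb F_2[x_1^{\pm1},x_2^{\pm1},x_3^{\pm1}]$. Vectors over $\mathcal A$ are finitely supported bit patterns on $\mathbb Z^3$, with dot product $\langle\cdot,\cdot\rangle$. The adjoint $\dagger$ for this product is transposition combined with $x_i\mapsto x_i^{-1}$.

Pauli operators modulo phases form $\mathcal A^{2q}$, with symplectic matrix $\Omega$. The checks are the columns of a matrix $\sigma:\mathcal A^{m_0}\to\mathcal A^{2q}$. The syndrome map is $\Gamma=\sigma^\dagger\Omega$, and $\Gamma\sigma=0$. All matrix identities descend to the torus.

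We call $H$ *topological* if $\ker\Gamma=\operatorname{im}\sigma$ [10]. This says that every finite Pauli operator commuting with the checks is a product of checks. Define
$$K=\ker\sigma,\qquad \mathcal C=\{\pi\in\mathcal A^{m_0}:\langle k,\pi\rangle=0\ \text{for all }k\in K\},\qquad Q=\mathcal C/\operatorname{im}\Gamma .$$
Thus $K$ consists of the *local relations* among checks, and $\mathcal C$ consists of the finite syndrome patterns that respect them. The class of a pattern in $Q$ is its *charge*. Set $d=1$ if $H$ is topological and $d=2$ otherwise.

**Lemma 1.** (a) A pattern of zero charge in a cube of side $r$ is created by a Pauli operator within distance $O(r)$ of the cube.

(b) The translates of a fixed charge through a cube of side $r$ span a space of dimension $O(r^d)$.

*Proof.* (a) Move the cube to the corner of the positive octant. The polynomial vectors in $\operatorname{im}\Gamma$ form a module over $\mathbb F_2[x_1,x_2,x_3]$. Division by a Gröbner basis for a degree order expresses the pattern with coefficients of degree $O(r)$. Each basis element has a fixed Pauli preimage.

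(b) By the growth rate of Hilbert functions [14], it suffices to show that $Q$ has Krull dimension at most $d$. Both $\mathcal C$ and $\operatorname{im}\Gamma$ have rank $m_0-\operatorname{rank}K$. Hence $Q$ is torsion and has dimension at most two.

If $H$ is topological, then $\operatorname{coker}\sigma\cong\operatorname{im}\Gamma$ is torsion-free, and so is free at each prime of height one. At such a prime, every functional on $\operatorname{im}\sigma$ extends to the whole Pauli module. This says that $\mathcal C=\operatorname{im}\Gamma$ at all primes of height one, so $\dim Q\le1$. ∎

**Definition 2.** A *mobile fermion* consists of a pattern $\pi$, an integer $N\ge1$, and Pauli operators $t_1,t_2,t_3$ with $\Gamma t_i=(1+x_i^N)\pi$, such that for all large $k$ an odd number of the three pairs of strings
$$\sum_{j=0}^{k-1}x_i^{jN}t_i\qquad(i=1,2,3)$$
anticommute.

This is the exchange test of Levin and Wen [15].

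### B. Statement of the theorems

**Theorem 1.** Suppose that $H$ has no mobile fermion, or is CSS, or has no local relations. There is an integer $L_0$, depending only on $H$, with the following property. For every $0\le\beta<\infty$ and every multiple $L$ of $L_0$, the state $\rho_\beta$ is exactly $R$-preparable with
$$R\le e^{C(1+\beta)}.$$
If there are no local relations, then $L_0=1$. If in addition $H$ is topological, as the cubic code is, then $R=O((1+\beta)e^{\beta/2})$.

The next version holds for all $L$ and uses only a fixed local classical ensemble.

**Theorem 2.** Under the same hypothesis, let $0<\epsilon<1$. Then $\rho_\beta$ can be prepared within $\epsilon$ in trace norm by a circuit of range
$$R=O\Big(\big[e^{b\beta}\log(L/\epsilon)\big]^{1/(3-d)}\Big).$$
The input consists of $O(1)$ qubits per site in $|0\rangle$ and the Gibbs state of a translation-invariant classical Hamiltonian. The range, couplings and local dimension of that Hamiltonian are independent of $L$ and $\epsilon$. The constant $b$ depends only on $H$, and $b=1$ if there are no local relations.

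**Theorem 3.** Suppose that $H$ is topological and has a mobile fermion. There is $\beta_0<\infty$ such that, for $\beta\ge\beta_0$ and $R\geq1$, every $R$-preparable state $\rho'$ satisfies
$$\tfrac12\|\rho_\beta-\rho'\|_1\ge1-2e^{-c(L/R)^3}.$$

## III. Cleaning excitations

### A. A normal form

Choose a matrix $\Phi:\mathcal A^{m_1}\to\mathcal A^{m_0}$ with image $\mathcal C$. If $K=0$, take $\Phi=I$. We write $e$ for a translate of a standard basis vector of $\mathcal A^{m_1}$, and call $\Phi e$ an *elementary pattern*.

Since $\mathcal C$ is the kernel of a map of free modules, $\ker\Phi$ is a third syzygy. The ring $\mathcal A$ has global dimension three, so $\ker\Phi$ is projective. This is the essential use of the spatial dimension. Finitely generated projective modules over $\mathcal A$ are free [16]. There is therefore an injective matrix $D:\mathcal A^{m_2}\to\mathcal A^{m_1}$ with image $\ker\Phi$.

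At primes of height at most two, the second syzygy $\mathcal C$ is free, so $D$ splits. Thus $\operatorname{coker}D^\dagger$ is supported at maximal ideals, and it is a finite set.

Because $\Gamma$ factors through $\Phi$, taking adjoints gives
$$\sigma=T\Phi^\dagger$$
for some matrix $T$. Each check is thus a product of the local Pauli operators $Te$. Their commutation matrix is $\Lambda=T^\dagger\Omega T$.

**Lemma 2.** There are a matrix $f$ over $\mathcal A$ and a diagonal matrix $\Theta$ with entries in $\{0,1\}$ such that
$$\Lambda=Df^\dagger+fD^\dagger+D\Theta D^\dagger,\qquad \Gamma T=\Phi fD^\dagger. \tag{1}$$
If $\Theta\neq0$, then $H$ has a mobile fermion. If $H$ is CSS or $K=0$, one can arrange that $\Theta=0$.

*Proof.* The checks commute, so $\Phi\Lambda\Phi^\dagger=0$. Hence $\Lambda\Phi^\dagger=DY$ for some $Y$. Since $\Phi^\dagger K=0$ and $D$ is injective, we have $YK=0$. The columns of $Y^\dagger$ therefore lie in $\mathcal C$, and $Y^\dagger=\Phi f$ for some $f$.

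The self-adjoint matrix $\Lambda'=\Lambda+Df^\dagger+fD^\dagger$ satisfies $\Lambda'\Phi^\dagger=0$, and hence $\Phi\Lambda'=0$. Thus $\Lambda'=DY'$ with $Y'\Phi^\dagger=0$. The columns of $Y'^\dagger$ lie in $\operatorname{im}D$, so $\Lambda'=D\Sigma D^\dagger$ for some $\Sigma$. Injectivity of $D$ gives $\Sigma=\Sigma^\dagger$.

We can write $\Sigma=\Sigma_1+\Sigma_1^\dagger+\Theta$, where $\Theta$ holds the constant terms of the diagonal. Replacing $f$ by $f+D\Sigma_1$ proves the first identity. The second follows from $\Gamma T=\Phi\Lambda$.

Suppose that $\Theta v=v$ for a standard basis vector $v$. Since $\operatorname{coker}D^\dagger$ is finite, there are $N$ and $u_i$ with $D^\dagger u_i=(1+x_i^N)v$. By (1), the operators $t_i=Tu_i$ move the pattern $\pi=\Phi fv$. Put
$$U_i=\sum_{j<k}x_i^{jN}u_i,\qquad \phi_i=\langle v,f^\dagger U_i\rangle .$$
Then $D^\dagger U_i=v+x_i^{kN}v$. For large $k$ and $i\ne j$, the far endpoints do not contribute, and
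$$\langle U_i,\Lambda U_j\rangle=\phi_i+\phi_j+1.$$
The sum over the three pairs is $1$, so we have a mobile fermion.

If $K=0$, then $m_2=0$. If $H$ is CSS, choose $\Phi,D,T$ block diagonal in the $X$ and $Z$ sectors. Then $\Lambda$ and $Y$ are block off-diagonal, and $f$ can be chosen so. This makes $\Sigma$ block off-diagonal, and $\Theta=0$. ∎

Until Section V we assume $\Theta=0$. The next lemma produces a syndrome together with a local decomposition of it into elementary patterns. For the toric code, such a decomposition includes a surface spanning every flux loop, however large the loop is.

**Lemma 3.** Add $m_2$ ancilla qubits per site. There are commuting local Pauli operators $\hat T_e$ and a constant-range circuit, beginning with their measurement, with the following property. On any input, the circuit outputs bit strings $a,\xi$ and a state with syndrome
$$s=\Phi a+\Phi f\xi. \tag{2}$$
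Up to a fixed relabeling, $a_e$ is the outcome of measuring $\hat T_e$.

*Proof.* Set $\hat T_e=Te\otimes Z(D^\dagger e)X(f^\dagger e)$, with a Hermitian choice of phase. Their commutation matrix is $\Lambda+Df^\dagger+fD^\dagger=0$. Measure them to obtain $a$. Then measure each ancilla in the $X$ basis to obtain $\xi$.

For a check $j$, the product of the $\hat T_e$ over $e\in\Phi^\dagger j$ is $\pm S_j\otimes X(f^\dagger\Phi^\dagger j)$. It commutes with the second measurement. Hence $s=s_0+\Phi a+\Phi f\xi$, with $s_0$ independent of the input and the outcomes.

Fix one possible outcome $(a^*,\xi^*)$. Its syndrome is realizable. Apply a fixed Pauli operator with that syndrome, and add $(a^*,\xi^*)$ to the record. This removes $s_0$. ∎

### B. Bundles of sinks

A cube contains $r^3$ translates of a pattern but only $O(r^d)$ independent charges. This redundancy replaces the explicit fractal geometry used in Ref. [3].

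For a finite family $J$ of patterns, let $V_J\subseteq Q$ be the span of their charges. For a linear functional $\lambda$ on $V_J$, let $|\lambda|$ count the members of $J$ on which it is nonzero.

**Lemma 4.** Fix $\pi\in\mathcal C$. For large $r$, there is a family $J$ of at least $r^3/2$ translates of $\pi$ through a cube of side $r$ such that
$$\sum_{\lambda\neq0}\tau^{|\lambda|}\le\exp(r^3\tau^{w})-1\qquad(0\le\tau\le1), \tag{3}$$
where $w\ge cr^{3-d}$.

We call any translate of $J$ a *bundle*.

*Proof.* Let $r_0=O(r^d)$ bound the dimension in Lemma 1(b), and set $w=\lfloor r^3/(2r_0)\rfloor$. Choose $J$ to maximize $|J|-w\dim V_J$. Comparison with the whole cube gives $|J|\ge r^3/2$. Maximality also gives
$$|J\setminus J'|\ge w(\dim V_J-\dim V_{J'})\qquad\text{for all }J'\subseteq J.$$
By Edmonds' base packing theorem [17], this is exactly the condition for $J$ to contain $w$ disjoint bases of $V_J$.

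Let $|\lambda|_i$ be the weight of $\lambda$ on the $i$th basis. The arithmetic–geometric mean inequality gives
$$\tau^{|\lambda|}\le \frac1w\sum_{i=1}^w\tau^{w|\lambda|_i}.$$
Summing over all $\lambda$ yields at most $(1+\tau^w)^{\dim V_J}$. Subtracting the term $\lambda=0$ proves (3). ∎

### C. Proof of Theorem 2

The classical variables are a Pauli operator $E$ and one bit $h_j$ per check. Give them the weight $\prod_j W(h_j,(\Gamma E)_j)$, where
$$W(1,s)=\tfrac12e^{-\beta},\qquad W(0,s)=e^{-\beta s}-\tfrac12e^{-\beta}.$$
These weights are positive and local, so they define the required classical Hamiltonian. Identify $h$ with the set of *missing checks* $\{j:h_j=1\}$. The ensemble has three properties:

1. The marginal of $E$ is proportional to $e^{-\beta|\Gamma E|}$.
2. Given $E$, checks are missing independently, each with probability at least $e^{-\beta}/2$.
3. Given $h$, the law of $E$ is invariant under multiplication by any Pauli operator whose syndrome lies in $h$.

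Call $e$ a *sink* if $\Phi e$ is supported in $h$. Suppose that each elementary pattern has at most $b$ checks, and that each check belongs to at most $b'$ such patterns.

Toss an independent coin, with success probability $e^{-\beta}/(2b')$, for every incident pair of a pattern and a check. By property 2, we can couple the coins to $h$ so that every check with a successful coin is missing. The sinks then contain an independent random set of density $\delta=(e^{-\beta}/(2b'))^b$.

If the sinks in a bundle $J$ fail to span $V_J$, some nonzero functional vanishes on all of them. The probability of this is at most the right side of (3), with $\tau=1-\delta$. Take $r^{3-d}=C\delta^{-1}\log(L/\epsilon)$. A union bound shows that, except with probability $\epsilon/2$, the sinks span every bundle of every column of $\Phi$.

In that event, Lemma 1(a) gives, for each $e$, a Pauli operator of range $O(r)$ that turns $\Phi e$ into a pattern supported in $h$. This operator can be chosen from the nearby bits of $h$.

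Run Lemma 3 on a product state, and apply these operators for all $e\in a+f\xi$. The syndrome now lies in $h$. Finally apply $E$. By property 3, the output conditioned on $h$ is the conditional average of $\Pi_{\Gamma E}/\operatorname{Tr}\Pi_0$. By property 1, averaging the latter over all $h$ gives $\rho_\beta$. The exceptional $h$ contribute at most $\epsilon$ in trace norm. ∎

## IV. Thermal instability at constant range

The logarithm in Theorem 2 comes from rare large regions with too few sinks. We now absorb these regions into the typical ones exactly. An unnormalized operator is called preparable if it is a nonnegative multiple of a preparable state.

### A. A splitting lemma

The following lemma is used three times.

**Lemma 5.** Attach commuting variables $y_v$ to the vertices of a finite graph of degree at most $\Delta$, where $\Delta\geq1$. Write $y_\gamma=\prod_{v\in\gamma}y_v$. Let $0<\zeta\le1$, and let $\eta_v$ be real numbers with $|\eta_v|\le\zeta/(6(\Delta+1))$. Then $\prod_v(1+\eta_vy_v)$ is a convex combination of products
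$$\prod_k(1+\omega_ky_{\gamma_k}),\qquad|\omega_k|\le\zeta^{|\gamma_k|},$$
in which the sets $\gamma_k$ are nonempty, disjoint and mutually nonadjacent.

*Proof.* Put $\theta=\Delta/(\Delta+1)$, so that $\theta^\Delta>1/3$. We process the vertices one at a time. We keep one active factor $1+\omega y_\gamma$ with $|\omega|\le\zeta^{|\gamma|}\theta^u$, where $u$ counts the unprocessed neighbors of $\gamma$.

If $u=0$, set this factor aside and activate any unprocessed factor. Otherwise take an unprocessed neighbor $v$, put $\eta'=2(\Delta+1)\eta_v$, and use
$$(1+\omega y_\gamma)(1+\eta_vy_v)=\theta\Big(1+\frac\omega\theta y_\gamma\Big)+\frac{1-\theta}2(1+\eta'y_v)+\frac{1-\theta}2(1+\omega\eta'y_{\gamma\cup\{v\}}).$$
Since $|\eta'|\le\zeta\theta^\Delta$, each branch preserves the bound. A factor is set aside only when it has no unprocessed neighbors, so it is not adjacent to any later factor. ∎

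### B. Extracting independent noise

We first separate out the mobile charges. Let $M\subseteq Q$ be the image of $\Phi f$. By (1), it is a quotient of $\operatorname{coker}D^\dagger$, so it is finite. It is therefore killed by an ideal $\mathfrak b=(x_1^N+1,x_2^N+1,x_3^N+1)$.

Let $Q^+=\mathcal A^{m_0}/\operatorname{im}\Gamma$. The Artin–Rees lemma [14] gives $M\cap\mathfrak b^{k}Q^+=0$ for a large power of two $k$. Hence $M$ embeds in $Q^+/\mathfrak b^kQ^+$. Translations by $L_0=Nk$ act trivially on this quotient.

Choose patterns $\pi_i$ whose charges form a basis of $M$. Extend the dual basis linearly to $Q^+/\mathfrak b^kQ^+$, and enlarge the unit cell by the factor $L_0$. All translates of $\pi_i$ now have the same charge. The extended functionals are translation-invariant sets of checks $g_i$ satisfying
$$\langle g_i,\pi_j\rangle=\delta_{ij},\qquad\langle g_i,\Gamma p\rangle=0\quad\text{for all }p. \tag{4}$$
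Add suitable $\pi_i$ to each column of $\Phi$, to obtain a matrix $\Phi_0$ with
$$\langle g_i,\Phi_0e\rangle=0\quad\text{for all }i,e. \tag{5}$$
If $M=0$, in particular if $K=0$, take $L_0=1$ and $\Phi_0=\Phi$.

We use two length scales, $r$ and $\ell$, to be fixed below.

Cover the translates of each column of $\Phi_0$ by bundles of side $r$, so that each cube of side $r$ meets $O(\log r)$ bundles. This is possible because a random nearby translate of a bundle covers a given site with probability at least $1/16$. Thus $O(\log r)$ translates suffice to cover each cube of a tiling.

Also partition the torus into a grid of *blocks* $B$ with sides between $\ell$ and $2\ell$. The *core* of a block consists of the sites at least $\ell/4$ from its boundary.

Consider the following list of patterns, with repetitions:

1. $\Phi_0e$, for every bundle $J$ and every $e\in J$;
2. the translate of each $\pi_i$ to each core site;
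3. the syndromes of all single-qubit operators $X$ and $Z$.

Omit the last two families if $M=0$. Let $b=O(1)$ bound the weights of the patterns; if $K=0$, then $b=1$. Each pattern overlaps $O(\log r)$ others.

Let $y_v$ shift a function on syndromes by the $v$th pattern. Adding each pattern independently with probability $\delta$ is described by the operator $\prod_v(1-\delta+\delta y_v)$. Its inverse is a positive multiple of $\prod_v(1-\frac{\delta}{1-\delta}y_v)$. Set
$$\delta=\frac{c\,e^{-b\beta}}{\log r}, \tag{6}$$
and apply Lemma 5 to this inverse with $\zeta=e^{-b\beta}$.

Let $\mu(s)=e^{-\beta|s|}$, defined on all bit strings $s$. Different $\gamma_k$ change disjoint sets of checks, so
$$\Big[\prod_k(1+\omega_ky_{\gamma_k})\mu\Big](s)=\mu(s)\prod_k\Big(1+\omega_k\frac{(y_{\gamma_k}\mu)(s)}{\mu(s)}\Big)\ge0.$$
Thus $\mu$ is a nonnegative function convolved with the independent noise. Since $e^{-\beta H}=\sum_s\mu(s)\Pi_s$, it suffices to prepare $\mathbb E[\Pi_{s'+\text{noise}}]$ for every fixed $s'$.

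Family 3 acts as the channel $\mathcal D$ that applies $X$ and $Z$ independently to each qubit with probability $\delta$.

Family 2 can be reduced to one nearly uniform bit for each pair $(B,i)$. The core has $V\ge c\ell^3$ sites. Regard each of its bits as uniform with probability $2\delta$, and as zero otherwise. Conditioning on the first uniform bit's position and on the values of all other bits leaves one uniform bit and a fixed shift.

The only remaining event is that no bit is uniform. It has weight $(1-2\delta)^V$. Distribute this weight proportionally among the components with zero shift. Together with that event, those components have weight at least $(1-\delta)^V$. The resulting bias is therefore at most
$$\Big(\frac{1-2\delta}{1-\delta}\Big)^V\le e^{-c\delta\ell^3}.$$

Absorb the fixed shifts into $s'$. For each $(B,i)$ we now have one core site and one bit $z_{B,i}$, recording the presence of $\pi_i$ there. Write $\pi(z)$ for the resulting pattern.

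Let $n_J$ be the noise bits of bundle $J$, with product law $\nu$. Store $n=\sum_Jn_J$ in one auxiliary qubit per $e$, and define
$$\Xi=\sum_{(n_J),\,z}\ \prod_J\nu(n_J)\ \Pi_{s'+\Phi_0n+\pi(z)}\otimes|n\rangle\langle n|,$$
$$G_{B,i}=\prod_{j\in g_i\cap B}S_j\otimes Z(\Phi_0^\dagger j).$$
On each term of $\Xi$, the operator $G_{B,i}$ equals $(-1)^{z_{B,i}}$ up to a sign fixed by $s'$. The auxiliary qubits will be discarded, so we may apply $\mathcal D$ to them as well. It remains to prepare
$$\mathcal D\Big[\prod_{B,i}(1+\eta_{B,i}G_{B,i})\,\Xi\Big],\qquad|\eta_{B,i}|\le e^{-c\delta\ell^3}. \tag{7}$$
When $M=0$, it remains only to prepare $\Xi$.

### C. Charges in bundles

**Lemma 6.** If $r^{3-d}\ge C(1+\beta)^2e^{b\beta}$, then $\Xi$ is $O(r+\ell)$-preparable. When $M=0$, it is $O(r)$-preparable.

*Proof.* The total charge $\kappa_J\in V_J$ of the noise in a bundle has the law
$$F_J(\kappa_J)\propto1+\sum_{\lambda\ne0}(1-2\delta)^{|\lambda|}(-1)^{\lambda(\kappa_J)}. \tag{8}$$
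By (3), (6) and the choice of $r$, the nonconstant coefficients sum to at most $1/r$.

Fix a basis of each $V_J$ inside $J$. Let $\Psi(\kappa,z)$ be the pattern obtained by expanding each $\kappa_J$ in this basis and adding $\pi(z)$. The map $\Psi$ is linear.

*The circuit.* Run Lemma 3. Assign each $e$ to one bundle containing it. Let $\kappa_J(a)$ be the total charge of the patterns $a_e\Phi_0e$ assigned to $J$.

The rest of the syndrome (2) is $(\Phi+\Phi_0)a+\Phi f\xi$. It is a known sum of bounded patterns with charges in $M$. Adding these charges within each block defines $z$. By Lemma 1(a), locally controlled Pauli operators of range $O(r+\ell)$ turn the syndrome into $\Psi(\kappa,z)$.

The record $(\kappa,z)$ always lies in the linear space $\mathcal W$ on which $\Psi$ is realizable. Let $\mathcal W'$ be the set on which $s'+\Psi$ is realizable. If it is empty, then $\Xi=0$. Otherwise it is a coset of $\mathcal W$.

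For each $\alpha\in\mathcal W'$, extend the circuit as follows. Apply a fixed Pauli operator with syndrome $s'+\Psi(\alpha)$, and add $\alpha$ to the record.

*The input.* Feed the circuit labeled $\alpha$ the operator
$$O_\alpha=\prod_JF_J\big(\kappa_J(\hat a)+\alpha_J\big),$$
where $\hat a$ denotes the outcomes $a$ regarded as commuting observables.

By (8), each factor is proportional to a convex combination of operators $1+\eta_JP_J$. Here $|\eta_J|\le1/r$, and $P_J$ is a signed product of the $\hat T_e$ with $e\in J$. The overlap graph of these operators has degree $O(\log r)$.

Lemma 5, with $\zeta=1$, now writes $O_\alpha$ as a nonnegative combination of products $\prod_k(1+\omega_kP_k)$. The Pauli operators $P_k$ have disjoint supports, and $|\omega_k|\le1$. Each such product is nonnegative and diagonal in a product basis. Thus $O_\alpha$ is a nonnegative combination of product states.

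*The output.* Let $P_0$ be the law of the unshifted record for a maximally mixed input. The circuit begins by measuring $\hat a$, so the input $O_\alpha$ only reweights its outcomes. After summing over $\alpha$, a final record $(\kappa,z)\in\mathcal W'$ has weight proportional to
$$\prod_JF_J(\kappa_J)\sum_{\alpha\in\mathcal W'}P_0\big((\kappa,z)+\alpha\big)=\prod_JF_J(\kappa_J).$$
Apply a uniformly random Pauli operator with zero syndrome. Given the record, the state is now proportional to $\Pi_{s'+\Psi(\kappa,z)}$.

Finally sample each $n_J$ from $\nu$ conditioned on having charge $\kappa_J$. Use Lemma 1(a) to replace the basis pattern of $\kappa_J$ by $\Phi_0n_J$. Keep $n$ and discard the other records. The result is proportional to $\Xi$. All the controlled operations can be grouped into $O(1)$ layers of gates of diameter $O(r+\ell)$. If $M=0$, the blocks are not used. ∎

### D. Mobile charges

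We now restore the biases in (7). Their size decays exponentially with the volume of a block. The cost of producing them from the noise $\mathcal D$ grows exponentially only with its surface area.

Call two labels $(B,i)$ and $(B',i')$ adjacent if their blocks are within distance $10\ell$. This graph has bounded degree. For a large constant $C_2$, put
$$\zeta=\delta^{C_2\ell^2},\qquad\ell=\lceil C\delta^{-1}\log(1/\delta)\rceil,$$
with $C$ large compared with $C_2$. Lemma 5 then reduces (7) to operators
$$\mathcal D\Big[\prod_k(1+\omega_kG_{\gamma_k})\,\Xi\Big],\qquad|\omega_k|\le\zeta^{|\gamma_k|}. \tag{9}$$

Consider one factor $1+\omega G_\gamma$. Call a face between blocks $B,B'$ *active* if, for some $i$, exactly one of $(B,i)$ and $(B',i)$ belongs to $\gamma$. By (4) and (5), $G_\gamma$ is supported within distance $O(1)$ of the active faces. If there are none, the factor is a nonnegative scalar and may be dropped.

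For an active face $F$, choose such an $i$. Let $V_F$ be a Pauli string that moves $\pi_i$ between the chosen core sites of $B$ and $B'$. It acts on $O(\ell)$ qubits and anticommutes with $G_\gamma$. It commutes with $\Xi$, because it only shifts the uniformly summed variable $z$.

Select a maximal family of active faces at mutual distance at least $10\ell$. Let $U$ be the union of the supports of their strings and of $G_\gamma$. Partition $U$ into cells $U_F$ by assigning each qubit to the nearest selected face. Each cell has diameter $O(\ell)$ and contains the support of its own $V_F$. Moreover $|U|=O(\ell^2|\gamma|)$, so for large $C_2$ we have
$$|\omega|\le\delta^{2|U|}. \tag{10}$$

Let $\mathcal V$ average over conjugation by the group generated by the selected strings. Define a linear map on $U$ by
$$\mathcal N(Y)=\mathcal D_U(Y)+\frac\omega2\,\mathcal D_U\big(\{G_\gamma,\mathcal V(Y)\}\big).$$
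The sets $U$ belonging to different $\gamma_k$ are disjoint. Also, $\Xi$ commutes with all the $V_F$ and $G_{\gamma_k}$. Applying these maps to $\Xi$, with $\mathcal D$ on the remaining qubits, therefore gives (9). We claim that $\mathcal N$ is a nonnegative combination of tensor products of channels on the cells.

The second term of $\mathcal N$ annihilates a Pauli operator $P$ unless $P$ commutes with $G_\gamma$ and with every selected $V_F$. In that case it sends $P$ to a real multiple of $P'=G_\gamma P$, with coefficient at most $|\omega|$ in modulus. The operator $P'$ anticommutes with each $V_F$, so it is nontrivial on every cell.

The second term is therefore a real combination of at most $4^{|U|}$ maps $\bigotimes_F\mathcal T_F$, with coefficients bounded by $|\omega|$, where
$$\mathcal T_F(Y)=2^{-|U_F|}\operatorname{Tr}(P_FY)\,P'_F,\qquad P'_F\ne I.$$

Let $\mathcal E_F$ be the completely depolarizing channel on a cell. Each map $\mathcal E_F\pm\mathcal T_F$ is a channel: it measures $P_F$ and, on outcome $o=\pm1$, prepares $(I\pm oP'_F)/2^{|U_F|}$. Averaging $\bigotimes_F(\mathcal E_F\pm\mathcal T_F)$ over all signs with a prescribed product gives $\mathcal E_U\pm\bigotimes_F\mathcal T_F$.

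To complete every term in this way, we need a multiple of $\mathcal E_U$ of at most $|\omega|4^{|U|}$. By (10), this is at most $(4\delta^2)^{|U|}$. The first term of $\mathcal N$ supplies it, because $\mathcal D_U-(4\delta^2)^{|U|}\mathcal E_U$ is a nonnegative combination of Pauli conjugations. This proves the claim.

Together with Lemma 6, it shows that $\rho_\beta$ is $O(r+\ell)$-preparable. Both scales are at most $e^{C(1+\beta)}$. If $K=0$ and $H$ is topological, then $M=0$ and $b=d=1$, so the range is $O((1+\beta)e^{\beta/2})$. This proves Theorem 1. ∎

## V. Thermal stability from a fermion

Now suppose that $H$ is topological and has a mobile fermion. We show that a state prepared by a short-range circuit must contain many large clusters of violated checks, whereas the cold Gibbs state contains few.

Join two checks if their distance is at most a constant exceeding the diameters of a set of generators of $K$. A *cluster* is a connected component of the violated checks. Each generating relation meets at most one cluster. Hence a cluster that is small compared with $L$ lifts to a pattern in $\mathcal C$.

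Choose $m\ge c(L/R)^3$ boxes of side $C_1R$, at mutual distance at least $C_1R$, where $C_1$ is a large constant. Call a box *dirty* if it meets a cluster of at least $R$ checks. This event depends only on the syndrome within distance $O(R)$ of the box.

**Lemma 7.** In a pure state prepared from a product state by a range-$R$ circuit, each box is dirty with probability at least $1/64$.

*Proof.* We first construct loop operators whose values are fixed unless the box is dirty.

Take a cubic lattice of spacing $N$ with its origin at the center of the box. Attach the translates of $t_1,t_2,t_3$ to its edges. Their product around a plaquette $\square$ has zero syndrome. Since $H$ is topological, it equals $\sigma k_\square$ for a finite $k_\square$, which we choose translation-covariantly. The sum of the $k_\square$ around an elementary cube belongs to $K$.

For $\pi'\in\mathcal C$, the plaquettes with $\langle k_\square,\pi'\rangle=1$ therefore form closed loops on the dual lattice. These loops bound a dual surface within distance $O(1)$ of the bounding box of $\pi'$. That surface is a set of edges whose parity around each $\square$ is $\langle k_\square,\pi'\rangle$.

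Add a qubit in $|0\rangle$ on each edge, and measure the checks coherently. For each cluster that meets the box and has fewer than $R$ checks, flip the edge qubits of its surface. The resulting state is $\psi=U|0\rangle$, where $U$ has range $O(R)$ with a constant independent of $C_1$.

For a path $\gamma$, let $W(\gamma)$ be the Hermitian Pauli product of its operators $t_i$ and of $Z$ on its edge qubits. If the box is not dirty, $W$ has a fixed value on the boundary of any flat square well inside the box.

Write $\varepsilon^2$ for the probability that the box is dirty. Let $W_1,W_2,W_3$ be the strings from the center to points $p_1,p_2,p_3$ at distance about $C_1R/4$ along the three axes. Let $\gamma'$ consist of the other two sides of the square spanned by the first two strings. The vectors
$$\varphi=U^\dagger W_1W_2\psi,\qquad\varphi'=U^\dagger W(\gamma')\psi$$
then agree, up to a phase, within $2\varepsilon$.

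Each vector is exactly $|0\rangle$ outside an $O(R)$-neighborhood of its path. The two neighborhoods meet only in balls $B_1,B_2$ of radius $O(R)$ around $p_1,p_2$. Consequently $\varphi$ is $|0\rangle$ everywhere outside $B_1\cup B_2$ with probability at least $1-4\varepsilon^2$.

The light cones of the two balls are disjoint. The marginal of $\varphi$ on them is thus a product $\varrho_1\otimes\varrho_2$, where $\varrho_i$ is the marginal of $U^\dagger W_i\psi$ on $B_i$. Its largest eigenvalue is at least $1-4\varepsilon^2$.

Let $\chi_i$ be a leading eigenvector of $\varrho_i$. The squared overlap of $\varphi$ with $\chi_1\otimes\chi_2\otimes|0\rangle$ is at least $1-8\varepsilon^2$. These vectors therefore agree, up to a phase, within $4\varepsilon$.

Choose a unitary $v_i$ on $B_i$ with $v_i|0\rangle=\chi_i$, and set $Y_i=Uv_i^\dagger U^\dagger W_i$. Then $Y_1Y_2\psi$ is within $4\varepsilon$ of a phase times $\psi$. The same argument applies to $Y_1Y_3$, with the same $Y_1$.

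The endpoint unitaries commute with each other and with the other strings. Hence the $Y_i$ have the same commutation signs as the $W_i$. By Definition 2, the unitaries $Y_1Y_2$ and $Y_1Y_3$ anticommute. Thus
$$2=\big\|[Y_1Y_2,\,Y_1Y_3]\psi\big\|\le16\varepsilon ,$$
and $\varepsilon^2\ge1/64$. ∎

*Proof of Theorem 3.* Expand each Boltzmann factor as in Ref. [1]:
$$e^{-\beta s_j}=e^{-\beta}+(1-e^{-\beta})\mathbf 1[s_j=0].$$
Let $h$ be the set of checks at which the first term is chosen. The thermal syndrome is contained in $h$, and $h$ has weight
$$e^{-\beta|h|}(1-e^{-\beta})^{|h^c|}\;\#\{\text{realizable }s\subseteq h\}.$$
Adding one check to $h$ multiplies the last factor by one or two. Conditioned on all the others, a check therefore belongs to $h$ with probability at most $p=2/(e^\beta+1)$. So the violated checks are stochastically dominated by an independent set of density $p$.

For that independent set, different boxes are dirty independently. Counting connected sets of $R$ checks bounds each probability by $CR^3(Cp)^R$. For $\beta\ge\beta_0$, this is at most $1/256$ for all $R\ge1$.

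In a pure range-$R$ state, the events are also independent, because their light cones are disjoint. By Lemma 7, each has probability at least $1/64$.

Measure whether at least $m/128$ boxes are dirty. By Hoeffding's inequality, this has probability at most $e^{-cm}$ in $\rho_\beta$. It has probability at least $1-e^{-cm}$ in every pure range-$R$ state, and hence in every $R$-preparable state. This proves the bound. If $L/R$ is too small to fit the boxes, the bound holds trivially for small enough $c$. ∎

## VI. Discussion

For translation-invariant topological qubit stabilizer codes in three dimensions, thermal topological order is decided by the diagonal matrix $\Theta$ in Eq. (1). Fractal logical operators and growing energy barriers do not affect the outcome. In particular, the quantum fractal codes of Ref. [3] are thermally trivial for every choice of their two polynomials.

The results concern circuit range. We do not claim that the classical label of the mixture in Theorem 1 can be sampled efficiently. Nor can shared classical randomness be removed in general, since the class includes the Ising ferromagnet. We have not addressed memory times or codes without translation invariance, such as the welded code.

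Three questions remain. The first is whether the divisibility condition in Theorem 1 can be dropped for codes with mobile charges, as it can in Theorem 2. The second is whether $e^{\beta/2}$ is the optimal exponential dependence of the range for the cubic code. The third is what replaces Lemma 2 in four or more dimensions, where $\ker\Phi$ need not be free.
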